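\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\smin}{s_{\min}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{The diameter of a random section in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute, up to universal constants, the typical diameter of a random
$l$-dimensional section of an arbitrary centrally symmetric convex body in
$\RR^n$. The formula holds for all $1\le l<n$, with no loss in the
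dimension. We also determine the probability that the section is
unusually long. This extends the theorem of Klartag and Vershynin to all
dimensions and all scales, and supplies its converse.
\end{abstract}

\section{Introduction}

The maximum and the minimum of a norm on the unit sphere of a random
subspace are quantities of a different nature. The maximum is governed by
large deviations, and its order follows from the concentration of measure.
The minimum is governed by small ball probabilities. Its reciprocal is the
radius of a random section of the unit ball of the norm, and our purpose
is to find the order of this radius.

Let $K\subset\RR^n$ be a centrally symmetric convex body and let
$\|\cdot\|=\|\cdot\|_K$ be the corresponding norm. We write
$R(K)=\frac12\diam(K)$ for its radius, $D^n$ for the Euclidean unit ball,
and $M$ for the average of the norm with respect to the uniform
probability measure $\sigma$ on $S^{n-1}$. Random subspaces are uniformly
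distributed in the Grassmannian $G_{n,l}$. Gaussian vectors and matrices
have independent $N(0,1)$ entries. The letters $c,C,c_1,\dots$ stand for
positive universal constants, which may change from line to line, and
$\asymp$ means equivalence up to such constants. The constants
$c_\eta,C_\eta$ depend only on $\eta$.

By Milman's form of Dvoretzky Theorem \cite{Mi}, a random section of small
enough dimension is nearly a Euclidean ball of radius $1/M$. Klartag and
Vershynin \cite{KV}, using the small ball estimate of Lata{\l}a and
Oleszkiewicz \cite{LO}, discovered that the bound on the radius may
persist much longer. They introduced the parameter
$$
d(K)=\min\big\{-\log\sigma\{x:\ \|x\|\le M/2\},\ n\big\}
$$
and proved that a random $E\in G_{n,l}$ satisfies
\begin{equation}\label{KV}
\big(\EE\,R(K\cap E)^l\big)^{1/l}\asymp 1/M
\qquad\text{for } l<c\,d(K).
\end{equation}
Lower bounds on $d(K)$ and almost isometric versions of \eqref{KV} were
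later found by Paouris, Pivovarov, Tikhomirov and Valettas
\cite{PV,PPV,PTV}. In higher dimensions the radius need not be of order
$1/M$. The classical tool there is the low $M^*$-estimate, see \cite{Go2},
and its sharpness was studied in \cite{GM,GMT,LPT}.

Two recent papers are closest to the present one. Mourtada \cite{Mo}
characterizes Gaussian small ball probabilities, up to constants in the
scale and in the exponent, through the local widths and the entropy of the
polar body. He gives an analogous characterization of the radii of
low-dimensional random sections beyond the Dvoretzky range. Gu\'edon,
Litvak, Tatarko and Vritsiou \cite{GLTV} prove an upper bound and two lower
bounds aimed at small codimensions. These bounds match for many
$\ell_p$-ellipsoids, which settles questions from \cite{GM,HKNPU}.

A formula valid for every body in every dimension has to be rather
delicate, since the radius may jump by an arbitrary factor between
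consecutive dimensions. Take $2\le l\le n/2$ and
$K=\delta D^k\times D^{n-k}$. If $k=l-1$, all $l$-dimensional sections have
radius at least $1$. If $k=l$, the typical radius tends to zero with
$\delta$. Widths and entropies that are known only up to constant factors
do not distinguish between these two bodies.

\medskip
We show that one Gaussian average is precise enough. For a Gaussian vector
$g$ in $\RR^n$, put
$$
\Delta(t)=\EE\,\dist(g,tK)^2,\qquad t\ge0,
$$
where the distance is Euclidean. This function is continuous and
decreases strictly from $n$ to $0$. Define $t_1>t_2>\dots>t_n>0$ by
$$
\Delta(t_k)=k-\tfrac12 .
$$

\begin{theorem}[Diameters in every dimension]\label{main}
Let $K\subset\RR^n$ be a centrally symmetric convex body, let $1\le l<n$,
and set
$$
r_l=\min\Big\{R(K),\ \frac{\sqrt{n-l}}{t_l}\Big\}.
$$
Then a random subspace $E\in G_{n,l}$ satisfies, for all $u\ge1$,
$$
\Prob\{R(K\cap E)>u\,r_l\}\le \frac Cu,\qquad
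\Prob\{R(K\cap E)<r_l/u\}\le \frac{C}{u^{1/20}}.
$$
In particular, the median of $\diam(K\cap E)$ is equivalent to $r_l$.
\end{theorem}

The same numbers govern the probability that a section is long. Set
$$
\pi_l(t)=\prod_{k=l}^n\min\Big\{1,\frac t{t_k}\Big\}.
$$

\begin{theorem}[Probability of a long section]\label{tail}
Let $K$, $l$ and $E$ be as above, and let $t>0$. Then
\begin{equation}\label{tail up}
\Prob\Big\{R(K\cap E)\ge C\,\frac{\sqrt{n-l}}{t}\Big\}\le\pi_l(t).
\end{equation}
Conversely, if $\sqrt{n-l}/t\le R(K)$, then for every $\eta>0$,
\begin{equation}\label{tail low}
\Prob\Big\{R(K\cap E)\ge c_\eta\frac{\sqrt{n-l}}{t}\Big\}
\ge\frac12\,\pi_l(t)^{1+\eta}.
\end{equation}
\end{theorem}

Inequality \eqref{tail low} is false for $\eta=0$, as we show at the end of
the paper. The next statement explains the relation to \eqref{KV}.

\begin{corollary}[Moments of the diameter]\label{moments}
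For positive integers $l,p$ with $l+p\le n$, a random $E\in G_{n,l}$
satisfies
$$
\big(\EE\,R(K\cap E)^p\big)^{1/p}\le C\,\frac{\sqrt{n-l}}{t_{l+p}}.
$$
Moreover, $t_k\asymp\sqrt n\,M$ for $1\le k\le c\,d(K)$.
\end{corollary}

The choice $p=l$ gives the upper bound in \eqref{KV}, which is its
nontrivial half. Thus the theorem of Klartag and Vershynin describes an
initial segment of the sequence $(t_k)$, on which this sequence is
essentially constant.

One may think of the $t_k$ as singular values associated with the norm.
For an $n\times l$ matrix $G$, write
$\smin(G,K)=\min_{x\in S^{l-1}}\|Gx\|_K$.

\begin{corollary}[Smallest singular value in an arbitrary norm]
\label{matrix}
Let $G$ be an $n\times l$ Gaussian matrix, $1\le l\le n$. Then the median
of $\smin(G,K)$ is equivalent to $t_l$, and for all $t,\eta>0$,
$$
\Prob\{\smin(G,K)\le ct\}\le\pi_l(t),\qquad
\Prob\{\smin(G,K)\le C_\eta t\}\ge\tfrac12\pi_l(t)^{1+\eta}.
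$$
\end{corollary}

For $K=D^n$ one has $t_l\asymp\sqrt n-\sqrt{l-1}$, and we recover the
familiar estimates for rectangular and square Gaussian matrices, see
\cite{RV}. For $l=1$ we get two-sided small ball estimates whose exponents
agree up to the factor $1+\eta$. Unlike those of \cite{Mo}, they are
expressed through a Gaussian average and not through metric data.

\medskip\noindent{\bf Remarks.}

{\bf 1.} Let $m=n-l$, let $P$ be an orthogonal projection with kernel of
dimension $k\le m$, and put $w=\EE\max_{x\in PK}\langle g,x\rangle$ and
$p=m-k+1$. Formula \eqref{dual} below gives $n-\Delta(t)\le k+2tw$. Hence
$t_{l+i}\ge(p-i)/(4w)$ for $0\le i<p$, and \eqref{tail up} yields
$$
\Prob\{R(K\cap E)\ge Cu\sqrt m\,w/p\}\le u^{-p},\qquad u\ge1.
$$
For symmetric bodies this strengthens \cite[Theorem 1.1]{GLTV}, which has
an additional term both in the radius and in the probability.

{\bf 2.} Without symmetry the diameter may have no typical order. For
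$K=[-1,\Lambda]^2$, half of the lines through the origin cut chords of
length at least $\Lambda$, while the chords cut by almost all of the other
lines stay bounded as $\Lambda\to\infty$.

{\bf 3.} The bound $C/u$ in Theorem \ref{main} is optimal, as one sees from
a long thin rectangle in the plane. We do not know the optimal form of the
second bound. In particular, we do not know whether $u^{-1/20}$ can be
replaced by $e^{-cu^2}$.

\medskip
The function $\Delta$ is familiar from the analysis of random convex
programs by Gordon's min-max theorem and by conic geometry
\cite{St,TOH,ALMT}. The general concentration bounds used there locate a
transition at dimension $l$ with an error of order
$\sqrt{\min\{l,n-l\}}$ or more. We remove this error for symmetric bodies
by means of the Gaussian correlation inequality. This is done in Section
\ref{s: distance}. In Section \ref{s: widths} we use the conic Crofton
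formula to compute the width of a random section in a random direction.
In Section \ref{s: diameters} we pass from widths to diameters, proving
Theorem \ref{main} and \eqref{tail up}. Section \ref{s: small ball}
contains the proofs of \eqref{tail low} and of the corollaries.

\section{The distance from a Gaussian vector to a convex body}
\label{s: distance}

Let $\gamma$ denote the standard Gaussian measure and $h_K$ the support
function of $K$. The function $F_t(x)=\dist(x,tK)^2$ satisfies
\begin{equation}\label{dual}
\begin{split}
F_t(x)&=\max_{z\in\RR^n}\big(2\langle x,z\rangle-|z|^2-2t\,h_K(z)\big),\\
|x|^2-F_t(x)&=\max_{y\in tK}\big(2\langle x,y\rangle-|y|^2\big).
\end{split}
\end{equation}
The maximizers are unique: $y=y(x)$ is the point of $tK$ nearest to $x$,
and $z=z(x)=x-y$. Both functions in \eqref{dual} are even and convex in
$x$. The first formula also shows that $\Delta$ is convex, and that it is
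continuously differentiable for $t>0$ with
\begin{equation}\label{derivative}
t\Delta'(t)=-2t\,\EE\,h_K(z(g))=-2\,\EE\langle y(g),z(g)\rangle .
\end{equation}

We begin by showing that $\Delta$ can be nearly constant over a long range
of scales only if it is close to an integer. This is the reason for the
half-integers in the definition of $t_k$. Related computations for cones
appear in \cite{GNP,Ka}.

\begin{lemma}\label{integers}
For all $t>0$ we have $\dist(\Delta(t),\mathbb Z)\le-2t\Delta'(t)$.
Consequently, for $0<t\le t_l$,
\begin{equation}\label{product}
\exp\Big(-\int_t^{t_l}(\Delta(v)-l+1)\,\frac{dv}v\Big)\le\pi_l(et).
\end{equation}
\end{lemma}

\begin{proof}
The map $z=\frac12\nabla F_t$ is odd and Lipschitz. By the convexity of the
two functions in \eqref{dual}, its Jacobian matrix $Q$ is symmetric with
$0\le Q\le I$ almost everywhere. Let $\bar Q=\EE\,Q(g)=\EE\,z(g)g^T$, and
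put
$$
\alpha=\EE\langle y(g),z(g)\rangle,\qquad \beta=\tr(\bar Q-\bar Q^2).
$$
Then $\tr\bar Q=\Delta(t)+\alpha$. The Hermite expansion of $z(x)-\bar Qx$
contains only terms of degree at least three, so
$$
\beta-\alpha=\EE|z(g)-\bar Qg|^2
\le\tfrac13\,\EE\tr(Q(g)-\bar Q)^2\le\tfrac13\beta .
$$
Thus $\beta\le\frac32\alpha$. Each eigenvalue $\lambda$ of $\bar Q$ is
within $2\lambda(1-\lambda)$ of $0$ or $1$. Therefore $\Delta(t)$ is within
$2\beta+\alpha\le4\alpha$ of an integer, and the first claim follows from
\eqref{derivative}.

Integrating the first claim over the interval where
$k-\frac12\le\Delta\le k$, we get
$\int_0^{t_k}(k-\Delta(v))_+\,dv/v\le1$. For $v\le t_l$,
$$
\Delta(v)-l+1\ge\sum_{k\ge l:\ t_k\ge v}\big(1-(k-\Delta(v))_+\big).
$$
Integrate this over $[t,t_l]$ against $dv/v$. The contribution of the index
$k$ is nonnegative, and it is at least $\log(t_k/t)-1$. This proves
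\eqref{product}.
\end{proof}

The main use of symmetry is in the next estimate. It relies on the
Gaussian correlation inequality of Royen \cite{Ro}, which states that
$\gamma(A\cap B)\ge\gamma(A)\gamma(B)$ for centrally symmetric convex sets
$A,B$. Applied to level sets, it shows that any two nondecreasing functions
of even convex functions of $g$ are nonnegatively correlated. The
particular cases that we need go back to Hu \cite{Hu} and Harg\'e
\cite{Ha}.

\begin{proposition}[Laplace transform of the distance]\label{laplace}
For all $t,\e>0$,
$$
Z(t,\e):=\EE\exp\Big(\frac{1-\e^{-2}}2\,F_t(g)\Big)
\le\exp\Big(-\int_t^{t/\e}\Delta(v)\,\frac{dv}v\Big),
$$
where the integral is oriented, and thus negative for $\e>1$.
\end{proposition}

\begin{proof}
Since $F_t(x)\le|x|^2$, the expectation is finite and may be differentiated
in $\e$. Differentiate, substitute $\e x$ for $x$ in the Gaussian
integrals, and use $F_t(\e x)=\e^2F_{t/\e}(x)$. The result is
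$$
\e\frac{\partial}{\partial\e}\log Z(t,\e)
=\frac{\EE\,F_{t/\e}(g)\,\Phi(g)}{\EE\,\Phi(g)},
$$
where
$$
\Phi(x)=\exp\Big(\frac{1-\e^2}2\big(|x|^2-F_{t/\e}(x)\big)\Big).
$$
Here $\Phi$ is a monotone function of an even convex function, increasing
if $\e<1$ and decreasing if $\e>1$. By the correlation inequality, the
ratio is at least $\Delta(t/\e)$ for $\e<1$, and at most $\Delta(t/\e)$ for
$\e>1$. As $Z(t,1)=1$, in both cases
$\log Z(t,\e)\le\int_1^\e\Delta(t/v)\,dv/v$, which is the claim.
\end{proof}

\section{Widths of random sections}\label{s: widths}

From now on $E_1\subset\dots\subset E_n=\RR^n$ is a uniformly distributed
flag of subspaces, $\xi$ is an independent Gaussian vector, and
$$
w_l=\max_{x\in K\cap E_l}\langle\xi,x\rangle .
$$
By $\chi_k$ we denote the length of a Gaussian vector in $\RR^k$,
independent of everything else.

Let $A$ be an $(n-l+1)\times n$ Gaussian matrix, and let $a$ be an
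independent Gaussian vector in $\RR^{n-l+1}$. Then
\begin{equation}\label{quotient}
\|a\|_{AK}=\min\{\|x\|:\ Ax=a\}
\quad\text{is distributed as}\quad \chi_{n-l+1}/w_l .
\end{equation}
Indeed, condition on $a$ and rotate it to the last coordinate axis. The
kernel of the first $n-l$ rows of $A$ then plays the role of $E_l$, and the
last row that of $\xi$.

We recall two facts of conic integral geometry. A closed convex cone
$\mathcal C\subset\RR^{n+1}$ has intrinsic volumes $v_0,\dots,v_{n+1}\ge0$,
whose sum is one. By the Steiner formula \cite[Section 3]{MT}, the squared
distance from a Gaussian vector to $\mathcal C$ is a mixture of the
variables $\chi^2_{n+1-i}$ with weights $v_i$. By the Crofton formula
\cite[(5.10)]{ALMT}, if $\mathcal C$ is not a subspace, then a random
subspace of codimension $k$ meets $\mathcal C\setminus\{0\}$ with
probability $p_k=2(v_{k+1}+v_{k+3}+\cdots)$.

\begin{lemma}\label{crofton}
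For every $s>0$ there is a random variable $N\in\{0,\dots,n\}$ such that
$$
\Prob\{N<l\}=\Prob\{w_l\ge\chi_{n-l+1}/s\},\qquad 1\le l\le n,
$$
and such that for all $\e>0$,
$$
\frac{1+\e}2\,\EE\,\e^N=
\EE\exp\Big(\frac{1-\e^{-2}}2\,
\min_{v\ge0}\big[F_{sv}(g)+(v-g_0)^2\big]\Big),
$$
where $g_0$ is a standard normal variable independent of $g$.
\end{lemma}

\begin{proof}
Consider the cone $\mathcal C=\{(x,v):\ \|x\|\le sv\}$. We have
$1=p_0\ge p_1\ge\dots\ge p_{n+1}=0$, so we may define $N$ by
$\Prob\{N\le n-k\}=p_k$. The subspace $\{(x,v):\ Ax=va\}$ is uniformly
distributed and has codimension $n-l+1$. It meets
$\mathcal C\setminus\{0\}$ exactly when $\|a\|_{AK}\le s$. So the first
identity follows from \eqref{quotient}.

Setting $p_{-1}=1$ and $p_{n+2}=0$, we have
$$
v_i=\tfrac12(p_{i-1}-p_{i+1})
=\tfrac12\Prob\{N=n+1-i\}+\tfrac12\Prob\{N+1=n+1-i\}.
$$
Hence the left hand side of the second identity is
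$\sum_iv_i\e^{n+1-i}$. The minimum on the right hand side is
$\dist((g,g_0),\mathcal C)^2$. It remains to use the Steiner formula and
the equality $\EE\exp(\frac12(1-\e^{-2})\chi_k^2)=\e^k$.
\end{proof}

\begin{proposition}[Deviations of the width]\label{width}
Let $1\le l\le n$ and $\nu=n-l+1$. If $0<2t\le t'$ and
$b=\Delta(t)-\Delta(t')$, then
\begin{equation}\label{width up}
\Prob\Big\{w_l\ge\frac{5\sqrt{\nu b}}{t}\Big\}
\le12\exp\Big(-\frac34b-\int_t^{t'}(\Delta(v)-l+1)\,\frac{dv}v\Big).
\end{equation}
If $t>0$ and $\frac12\le q\le l-\Delta(t)$, then for all $u\ge1$,
\begin{equation}\label{width low}
\Prob\Big\{w_l<\frac{\sqrt{\nu q}}{ut}\Big\}\le Cu^{-1/4}.
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{width up}, we apply Lemma \ref{crofton} with $\e=t/t'$ and
$s=t/(3\sqrt b)$. Put $\lambda=\e^{-2}-1\ge3$ and $U=|g_0|+\chi_2$. Recall
that $\Prob\{\chi_2\ge x\}=e^{-x^2/2}$ for $x\ge0$. Hence for every
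$v\ge0$,
$$
e^{-\lambda(v-g_0)^2/2}\le\Prob\{U\ge v\mid g_0\}.
$$
On the event $U\ge v$ we have $F_{sU}\le F_{sv}$. Therefore
$$
\max_{v\ge0}\,e^{-\lambda[F_{sv}(g)+(v-g_0)^2]/2}
\le\EE\big(e^{-\lambda F_{sU}(g)/2}\mid g,g_0\big),
$$
which gives $\EE\,\e^N\le2\,\EE\,Z(sU,\e)$. Consider the function
$$
J(\tau)=\int_\tau^{\tau/\e}(\Delta(v)-l+1)\,\frac{dv}v
=\int_1^{1/\e}(\Delta(\tau v)-l+1)\,\frac{dv}v .
$$
It is convex, and $tJ'(t)=-b$. Thus $J(\tau)\ge J(t)+b-b\tau/t$ for all
$\tau>0$. By Markov's inequality and Proposition \ref{laplace},
$$
\Prob\{N<l\}\le\e^{1-l}\,\EE\,\e^N\le2\,\EE\,e^{-J(sU)}
\le2e^{-J(t)-b}\,\EE\,e^{\sqrt b\,U/3}.
$$
Now $\sqrt b\,U/3\le 2b/9+U^2/8$ and
$\EE e^{U^2/8}\le\EE e^{\chi_3^2/4}<3$. So
$\Prob\{N<l\}\le6e^{-J(t)-3b/4}$. Since $\chi_\nu\le\sqrt{2\nu}$ with
probability at least $1/2$, we have
$\Prob\{w_l\ge\sqrt{2\nu}/s\}\le2\Prob\{N<l\}$, and \eqref{width up}
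follows.

For \eqref{width low}, let $\e>1$ and $s=\e^2t/\sqrt q$. We bound the
minimum in Lemma \ref{crofton} by the value at $v=\sqrt q/\e$, for which
$sv=\e t$. Computing the integral in $g_0$ and using Proposition
\ref{laplace}, we obtain
$$
\frac{1+\e}2\,\EE\,\e^N\le Z(\e t,\e)\cdot\e\,e^{(\e^2-1)v^2/2}
\le\e^{\Delta(t)}\cdot\e\,e^{q/2}.
$$
Hence $\Prob\{N\ge l\}\le\e^{-l}\,\EE\,\e^N\le2(e/\e^2)^{q/2}$. Since
$\chi_\nu\ge c\sqrt\nu$ with probability at least $1/2$,
$$
\Prob\{w_l<c\sqrt\nu/s\}\le4(e/\e^2)^{q/2}.
$$
We may assume that $cu\ge e$. Then the choice $\e^2=cu$ gives
\eqref{width low}.
\end{proof}

The two estimates match at the typical scale.

\begin{corollary}[The typical width]\label{typical}
Let $\kappa=l-\Delta(2t_l)>\frac12$ and $W=\sqrt{\nu\kappa}/t_l$. Then for
all $u\ge1$,
$$
\Prob\{W/u\le w_l\le uW\}\ge1-Cu^{-1/4}.
$$
\end{corollary}

\begin{proof}
We may assume that $u\ge5$. The lower bound on $w_l$ follows from
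\eqref{width low} with $t=2t_l$ and $q=\kappa$. For the upper bound we use
\eqref{width up} with $t'=2t_l$ and $t\le t_l$. Then
$b\ge\kappa-\frac12$, with equality for $t=t_l$. By continuity we can
choose $t$ so that $5\sqrt b/t=u\sqrt\kappa/t_l$. The function
$\Delta-l+1$ is at least $\frac12$ on $[t,t_l]$, and at least
$1-\kappa\ge-b$ on $[t_l,2t_l]$. As $\frac34-\log2>\frac1{20}$,
$$
\Prob\{w_l\ge uW\}\le12\Big(\frac t{t_l}\Big)^{1/2}e^{-b/20}
=12\Big(\frac{5\sqrt b}{u\sqrt\kappa}\Big)^{1/2}e^{-b/20}\le Cu^{-1/2}.
$$
This completes the proof.
\end{proof}

\section{Diameters of random sections}\label{s: diameters}

The upper bounds on the diameter are now within reach, thanks to the term
$\frac34b$ in \eqref{width up}.

\begin{proof}[Proof of \eqref{tail up}]
Let $\tau\le t_l/2$ and $b=\Delta(\tau)-\Delta(t_l)$. Condition on $E_l$
and test $\xi$ against a longest vector of $K\cap E_l$. We see that
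$w_l\ge\sqrt b\,R(K\cap E_l)$ with conditional probability at least
$\Prob\{|g_0|\ge\sqrt b\}\ge ce^{-3b/4}$. So \eqref{width up} with
$t'=t_l$, together with \eqref{product}, gives
$$
\Prob\{R(K\cap E_l)\ge5\sqrt{n-l+1}/\tau\}\le C_1\pi_l(e\tau),
$$
where $C_1\ge1$. If $t<t_l$, we take $\tau=t/(eC_1)$ and note that
$C_1\pi_l(t/C_1)\le\pi_l(t)$. If $t\ge t_l$, then $\pi_l(t)=1$ and there is
nothing to prove.
\end{proof}

To find a long vector in $K\cap E_l$, we first find one in a section of
larger dimension $l+j$ and then move it into $E_l$. The first step rests on
the following observation.

\begin{lemma}\label{increment}
Let $1\le l<l+j\le n$ and $L=K\cap E_{l+j}$. Then for $u\ge1$,
$$
\Prob\{w_{l+j}-w_l>u\sqrt{j+1}\,R(L)\}\le1/u .
$$
\end{lemma}

\begin{proof}
Condition on $E_{l+j}$ and write $E_l=E_{l+j}\cap\ker B$, where $B$ is a
$j\times n$ Gaussian matrix. Let $G=(\xi,B^T)$. By the minimax theorem,
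$$
w_l=\inf_{v\in\RR^j}h_L(\xi+B^Tv)\ge\min_{x\in S^j}h_L(Gx).
$$
Gordon's inequality \cite{Go1} states that the expectation of the last
minimum is at least $\EE\,h_L(\xi)-\sqrt{j+1}\,R(L)$. Since
$h_L(\xi)=w_{l+j}\ge w_l$, the claim follows from Markov's inequality.
\end{proof}

In the second step we correct a long vector by a vector orthogonal to it.
Corrections of this kind were used for lower bounds in \cite{HKNPU}, see
also \cite{GLTV}.

\begin{lemma}[Descent in dimension]\label{descent}
Let $1\le l<l+j\le n$ and $L=K\cap E_{l+j}$. Let $A$ be a $(j+1)\times n$
Gaussian matrix and $a\in\RR^{j+1}$ a Gaussian vector, independent of each
other and of the flag. Then for every $r>0$,
\begin{align*}
\Prob\{R(K\cap E_l)\ge r/2\}
&\ge\Prob\{R(L)\ge r,\ 2ra\in AL\}\\
&=\Prob\{R(L)\ge r,\ w_l\ge2r\chi_{j+1}\}.
\end{align*}
\end{lemma}

\begin{proof}
Condition on $E_{l+j}$ and assume that $R(L)\ge r$. The equality is
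\eqref{quotient} for the body $L$ in the space $E_{l+j}$.

Let $x_0$ be a unit vector with $R(L)x_0\in L$, and put
$L_0=L\cap x_0^\perp$. For $x\in L$ we have
$\langle x,x_0\rangle x_0\in L$, so $L\subset\RR x_0+2L_0$. Let $P$ be the
orthogonal projection onto $(Ax_0)^\perp$. Then $2ra\in AL$ implies
$rPa\in PAL_0$. The projection $P$ is independent of $a$ and of the
restriction of $A$ to $x_0^\perp$. So the latter event has the same
probability as the event $rBx_0\in BL_0$, where $B$ is a $j\times n$
Gaussian matrix. If $rBx_0=By$ with $y\in L_0$, then $(rx_0-y)/2$ lies in
$L\cap\ker B$ and has length at least $r/2$. Finally, $L\cap\ker B$ is
distributed as $K\cap E_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first inequality is trivial if $r_l=R(K)$. Otherwise it follows from
\eqref{tail up}, because $\pi_l(t)\le t/t_l$.

We turn to the second inequality. Let $m=n-l$ and $\nu=m+1$, let $\kappa$
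and $W$ be as in Corollary \ref{typical}, and let $u\ge5$. Put
$j=\lceil u^6\kappa\rceil$ if this number is at most $m/2$, and $j=m$
otherwise. In both cases $j+1\le4u^6\kappa$. Set $L=K\cap E_{l+j}$. In what
follows we discard a bounded number of events, each of probability at most
$Cu^{-1/4}$.

We claim that $R(L)\ge r_l/(3u^2)$. This is clear if $j=m$, as then $L=K$.
In the other case we apply \eqref{width low} in dimension $l+j$, with
$t=t_l$ and $q=j$, and Corollary \ref{typical} in dimension $l$. We get
$$
w_{l+j}\ge\frac{\sqrt{\nu j/2}}{u\,t_l},\qquad
w_l\le uW\le\frac{\sqrt{\nu j}}{u^2t_l}.
$$
Hence $w_{l+j}-w_l\ge\sqrt{\nu j}/(2ut_l)$, and the claim follows from
Lemma \ref{increment}.

Now take $r=r_l/(4u^5)\le R(L)$. By Markov's inequality we may assume that
$\chi_{j+1}\le u\sqrt{j+1}\le2u^4\sqrt\kappa$. Using Corollary
\ref{typical} once more,
$$
2r\chi_{j+1}\le r_l\sqrt\kappa/u\le W/u\le w_l .
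$$
Lemma \ref{descent} shows that $R(K\cap E_l)\ge r_l/(8u^5)$ with
probability at least $1-Cu^{-1/4}$. This proves the theorem.
\end{proof}

\section{Long sections and the small ball probability}
\label{s: small ball}

By Lemma \ref{descent}, in order to prove \eqref{tail low} we need a lower
bound on the Gaussian measure of a small dilate of $AL$. The next lemma
bounds the rate at which the measure of a dilate can decay. It is a
variation on the volumetric inequality of Klartag \cite{Kl}, on which the
proof of \eqref{KV} was based.

\begin{lemma}\label{doubling}
Let $T\subset\RR^k$ be a centrally symmetric convex body, and let $G$ be a
$k\times(i+1)$ Gaussian matrix, $i\ge1$. Then for all $\lambda\ge1$,
$$
\Prob\{\smin(G,T)\le1\}\le(64\lambda)^i\,\frac{\gamma(2T)}{\gamma(\lambda T)}.
$$
\end{lemma}

\begin{proof}
Write $D=D^{i+1}$ and $S=S(T)=\{x\in D:\ Gx\in T\}$. For $x\ne0$ the set
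$S\cap x^\perp$ is independent of $Gx$, and the quantity
$$
\alpha(T)=\vol(D)\;\EE\,\frac1{\vol_i(S\cap x^\perp)}
$$
does not depend on $x$. By Brunn's theorem,
$\vol(S)\le2\vol_i(S\cap x^\perp)$. Hence
$$
1=\int_D\EE\,\frac{\mathbf 1_{\{Gx\in T\}}}{\vol(S)}\,dx
\ge\tfrac12\gamma(T)\alpha(T).
$$
We apply this to $\lambda T$. Since $S(\lambda T)\subset\lambda S(T)$,
$$
\alpha(T)\le\lambda^i\alpha(\lambda T)\le2\lambda^i/\gamma(\lambda T).
$$

If $\smin(G,T)\le1$, then $S$ contains a unit vector $x_0$. The set
$\frac34x_0+\frac14S$ then lies in $S\cap\{|x|\ge\frac12\}$. Also, if
$x\in S$ and $|x|\ge\frac12$, then $S$ contains the convex hull of $\pm x$
and $S\cap x^\perp$, whence $\vol(S)\ge\vol_i(S\cap x^\perp)/(i+1)$.
Therefore
\begin{align*}
\Prob\{\smin(G,T)\le1\}
&\le4^{i+1}\int_{\frac12\le|x|\le1}
\EE\,\frac{\mathbf 1_{\{Gx\in T\}}}{\vol(S)}\,dx\\
&\le4^{i+1}(i+1)\,\gamma(2T)\,\alpha(T).
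\end{align*}
It remains to note that $2(i+1)4^{i+1}\le64^i$.
\end{proof}

For $0\le i<k$, let $\Med_i(T)$ be the smallest median of $\smin(G,T)$,
where $G$ is a $k\times(i+1)$ Gaussian matrix. These numbers do not
increase with $i$. We write $\log_+x=\max\{\log x,0\}$.

\begin{lemma}\label{small ball}
For every centrally symmetric convex body $T\subset\RR^k$, every $s>0$ and
every $0<\theta<1$,
$$
\log\frac1{\gamma(sT)}\le C_\theta k
+\frac1\theta\sum_{i=0}^{k-1}\log_+\frac{\Med_i(T)}s .
$$
\end{lemma}

\begin{proof}
Define $\lambda>1$ by $256\lambda=\lambda^{1/\theta}$. Let $i(s)$ be the
number of indices $i$ with $\Med_i(T)>s/2$. If $i(s)=0$, then
$\gamma(sT)\ge1/2$. Otherwise
$$
\gamma(\lambda sT)\le(256\lambda)^{i(s)}\gamma(sT).
$$
For $i(s)=k$ this is clear by a change of variables. For $1\le i(s)<k$ it
follows from Lemma \ref{doubling} with $i=i(s)$, applied to the body $sT/2$
and the factor $2\lambda$. We iterate along $s,\lambda s,\lambda^2s,\dots$
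until $i(\cdot)$ vanishes, and obtain
$$
\log\frac1{2\gamma(sT)}\le\frac{\log\lambda}\theta\sum_{p\ge0}i(\lambda^ps)
\le\frac1\theta\sum_{i=0}^{k-1}
\Big(\log_+\frac{2\Med_i(T)}s+\log\lambda\Big).
$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{tail low}]
Put $m=n-l$ and $\theta=(1+\eta)^{-1/2}$. Suppose first that $t<t_l$, and
let $p\ge1$ be the number of indices $k\ge l$ with $t_k>t$. We shall prove
that
\begin{equation}\label{almost}
\Prob\{R(K\cap E_l)\ge c\sqrt m/t\}
\ge\tfrac12\,e^{-C_\eta p}\,\pi_l(t)^{1+\eta}.
\end{equation}

Let $j=p$ if $p\le m/2$, and $j=m$ otherwise, so that $j+1\le3p$. Set
$L=K\cap E_{l+j}$ and $r=c\sqrt m/t$. If $c\le1$ is small enough, then
\begin{equation}\label{long}
\Prob\{R(L)\ge r\}\ge3/4 .
\end{equation}
Indeed, for $j=m$ this follows from the assumption $\sqrt m/t\le R(K)$.
Otherwise $t_{l+j}\le t$, so $r_{l+j}\ge\sqrt{m/2}/t$ and Theorem
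\ref{main} applies.

Let $T=AL\subset\RR^{j+1}$, with $A$ as in Lemma \ref{descent}. We estimate
the random variables $\Med_i(T)$ for $0\le i\le j$. Let $G=(a,G')$ be an
independent $(j+1)\times(i+1)$ Gaussian matrix, and let $P$ be the
orthogonal projection whose kernel is the range of $G'$. Then
$$
\smin(G,T)\le\min_{v\in\RR^i}\|a+G'v\|_T=\|Pa\|_{PAL}.
$$
The rank of $P$ is $j+1-i$. By \eqref{quotient} for the body $L$, the right
hand side is distributed as $\chi_{j+1-i}/w_{l+i}$. Put
$$
k_i=l+\lceil\theta i\rceil,\qquad
q_i=l+i-\Delta(t_{k_i}),\qquad
s_i=t_{k_i}\sqrt{\frac{j+1}{(m+1)q_i}} .
$$
Note that
$q_i=\lfloor(1-\theta)i\rfloor+\frac12\ge\frac14(1-\theta)(i+1)$, and that
$\frac{j+1-i}{m+1-i}\le\frac{j+1}{m+1}$. By \eqref{width low} for $w_{l+i}$
and Markov's inequality for $\chi_{j+1-i}$, we have for $u\ge1$
$$
\Prob\{\Med_i(T)>u^2s_i\}\le2\Prob\{\smin(G,T)>u^2s_i\}\le Cu^{-1/4}.
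$$
Thus $\EE\log_+(\Med_i(T)/s_i)\le C$. So with probability at least $3/4$,
\begin{equation}\label{medians}
\sum_{i=0}^j\log_+\frac{\Med_i(T)}{s_i}\le C(j+1).
\end{equation}

Next we bound the deterministic sum $\sum_i\log_+(2rs_i)$. We have
$$
2rs_i\le C_\eta\frac{t_{k_i}}t\sqrt{\frac{j+1}{i+1}},\qquad
\sum_{i=0}^j\log\frac{j+1}{i+1}\le j+1 .
$$
For every $k\ge l$, there are at most $(k-l+1)/\theta$ indices $i$ with
$k_i\le k$. Since the sequence $\log_+(t_k/t)$ is nonincreasing, summation
by parts gives
$$
\sum_{i=0}^j\log_+\frac{t_{k_i}}t
\le\frac1\theta\sum_{k=l}^n\log_+\frac{t_k}t
=\frac1\theta\log\frac1{\pi_l(t)} .
$$
We insert these estimates into Lemma \ref{small ball} with $s=1/(2r)$. On
the event \eqref{medians} we obtain
$$
\gamma\big(T/(2r)\big)\ge e^{-C_\eta p}\,\pi_l(t)^{1/\theta^2}.
$$
The events in \eqref{long} and \eqref{medians} occur together with
probability at least $1/2$. So Lemma \ref{descent} yields \eqref{almost}.

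It remains to remove the factor $e^{-C_\eta p}$. Given any $t$ with
$\sqrt m/t\le R(K)$, put $t'=e^{C_\eta}t$. If $t'\ge t_l$, then
$r_l\ge\sqrt m/t'$, and \eqref{tail low} follows from Theorem \ref{main}.
Otherwise we apply \eqref{almost} to $t'$, and observe that
$\pi_l(t)\le e^{-C_\eta p}\pi_l(t')$ for the corresponding $p$. This
completes the proof of Theorem \ref{tail}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moments}]
For $u\ge1$ we have $\pi_l(t_{l+p}/u)\le u^{-p-1}$. The moment estimate
follows by integrating \eqref{tail up}.

For the second claim, note that $R(K\cap E_1)=1/\|x\|$ with $x$ uniform on
$S^{n-1}$. This is at least $1/(2M)$ with probability at least $1/2$. So
Theorem \ref{main} gives $t_k\le t_1\le C\sqrt n\,M$. Let $c_1$ be the
constant in \eqref{tail low} for $\eta=1$, and put
$t=\frac12c_1\sqrt{n-1}\,M$. If $R(K)<\sqrt{n-1}/t$, then the triangle
inequality $\sqrt n\le\sqrt{\Delta(t_k)}+t_kR(K)$ shows that $t_k\ge t/2$
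for all $k\le n/4$. Otherwise, let $p$ be the number of indices with
$t_k>t$. By \eqref{tail low} with $l=1$,
$$
e^{-d(K)}\ge\sigma\{x:\ \|x\|\le M/2\}
\ge\tfrac12(t/t_1)^{2p}\ge\tfrac12c^{\,p}.
$$
Hence $p\ge c'd(K)-1$, and $t_k>t$ for $1\le k\le c'd(K)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{matrix}]
Apply Theorems \ref{main} and \ref{tail} to the body
$K'=K\times\Lambda D^N$ in $\RR^{n+N}$. We realize the random subspace as
$E=\{(Gx,G'x):\ x\in\RR^l\}$, where $G'$ is an independent $N\times l$
Gaussian matrix. Let $\Lambda\to\infty$. Then $R(K')\to\infty$, and
$\Delta_{K'}(t)\to\Delta_K(t)$ for $t>0$. So $t_k(K')$ tends to $t_k(K)$
for $k\le n$, and to zero for $k>n$. Also, almost surely,
$$
\frac{R(K'\cap E)}{\sqrt{n+N-l}}\longrightarrow
\max_{x\in S^{l-1}}
\frac{\sqrt{|Gx|^2+|G'x|^2}}{\sqrt{n+N-l}\;\|Gx\|}.
$$
As $N\to\infty$, the right hand side tends to $1/\smin(G,K)$ by the law of
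large numbers. All the estimates pass to the limit after the constants are
changed by a factor of two.
\end{proof}

\noindent{\bf Remark.} One cannot take $\eta=0$ in Corollary \ref{matrix},
and hence not in Theorem \ref{tail}. Let $K$ be the ellipsoid with
semi-axes $4^{-1},\dots,4^{-n}$. For each $p\le n$ it contains the box
defined by $|x_i|\le2^{-i-p-1}$ for $i\le p$ and $x_i=0$ for $i>p$. It
follows that $\Delta(C4^p)\le n-p+\frac12$, that is, $t_{n-p+1}\le C4^p$.
Thus $\pi_1(1)\ge c^n\prod_{p\le n}4^{-p}$. On the other hand,
$$
\Prob\{\|g\|\le u\}\le\vol(uK)\le(Cu/\sqrt n)^n\prod_{p\le n}4^{-p},
$$
which for fixed $u$ and large $n$ is smaller than $\frac12\pi_1(1)$.

\end{document}
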